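\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Free boundaries in measurable media]{Almost everywhere regularity of free boundaries for the obstacle problem with bounded measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R35, 35J86, 28A75, 42B37, 76D27}
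\keywords{Obstacle problem, Hele-Shaw flow, mean value sets, measurable coefficients, elliptic measure, rectifiability, square functions}

\begin{abstract}
Let $L=\dv(A\nabla\,\cdot\,)$ be a symmetric uniformly elliptic operator in $\R^n$, $n\ge2$, and let $f$ be bounded between two positive constants. Both $A$ and $f$ are only assumed to be measurable. We consider expanding families of solutions of the obstacle problem $Lu=f\one_{\{u>0\}}$, such as those given by the Hele-Shaw flow or by Caffarelli's mean value sets. We prove that at almost every point swept by the free boundary the solution has a unique half-space blow-up, the pressure has a non-degenerate linear expansion, and the arrival time is differentiable. At almost every time the flux through the free boundary is absolutely continuous with respect to $\HH$ and is carried by a rectifiable set. In particular, this holds for the elliptic measure of almost every mean value set. Rectifiability does not extend to the whole free boundary: for a suitable scalar coefficient taking three values, its dimension stays as close to $n$ as we wish during an interval of times.
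\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

This paper is concerned with the free boundary of the obstacle problem when nothing is known about the medium except ellipticity. Let $\Omega\subset\R^n$, $n\ge2$, be open and let $Lu=\dv(A\nabla u)$, where $A$ is a measurable symmetric matrix. We are also given a measurable function $f$, and we assume that for some $\Lambda\ge1$
\begin{equation}\label{ell}
\Lambda^{-1}|\xi|^2\le A(x)\xi\cdot\xi\le\Lambda|\xi|^2,\qquad \Lambda^{-1}\le f(x)\le\Lambda,
\end{equation}
for all $\xi\in\R^n$ and almost every $x\in\Omega$. By a \emph{solution} we mean a function $u\in W^{1,2}_\loc(\Omega)$ such that
\begin{equation}\label{obs}
u\ge0,\qquad Lu=f\,\one_{\{u>0\}}\quad\text{weakly in }\Omega.
\end{equation}
Solutions are continuous, and $\Gamma(u):=\Omega\cap\partial\{u>0\}$ is called the free boundary.

For the Laplacian and smooth $f$, Caffarelli \cite{C1,C2} proved that $\Gamma(u)$ is a smooth hypersurface near every point at which the contact set $\{u=0\}$ has positive density. At such points $u$ has a unique blow-up, which is a half-space solution. This theory has been extended to Dini continuous $f$ by Blank \cite{Bl}, to Lipschitz matrices by Focardi, Gelli, and Spadaro \cite{FGS}, and to H\"older matrices by Andreucci and Focardi \cite{AF}. Below the Dini threshold blow-ups need not be unique \cite{Bl}, and for data in VMO Blank and Hao \cite{BH2} obtained Reifenberg flatness at regular points.

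Much less is known under \eqref{ell} alone. Blank and Hao \cite{BH1} showed that solutions grow quadratically away from $\Gamma(u)$, so that $\Gamma(u)$ is porous. Their motivation was Caffarelli's mean value theorem \cite{C3}. Given $x_0\in\R^n$ and $R>0$, let $u\ge0$ be the compactly supported solution of
\begin{equation}\label{mv}
Lu=\one_{\{u>0\}}-t\,\delta_{x_0}\quad\text{in }\R^n,\qquad t=R^n,
\end{equation}
and put $D_R(x_0)=\{u>0\}$. These \emph{mean value sets} are nested, are comparable to the balls $B(x_0,R)$, and play the role of balls in the mean value property for $L$. The problem of understanding their geometry was raised by Aryal and Blank \cite{AB}, who proved connectedness, a density bound, and continuous expansion. For coefficients which homogenize, Aleksanyan and Kuusi \cite{AK} developed a regularity theory at large scales. Their results do not concern the infinitesimal structure of $\Gamma(u)$.

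Since regularity fails for individual solutions, it is natural to ask what happens for a typical member of a one-parameter family. For the Laplacian this is the subject of generic regularity, see Monneau \cite{Mo}, Figalli, Ros-Oton, and Serra \cite{FRS}, and the recent work \cite{K}. The differentiability of the Hele-Shaw arrival time is studied in \cite{CKM}. Our goal is to decide whether, for measurable data, the typical free boundary is regular at its typical point, and whether it has finite perimeter. The first answer is positive and the second is negative.

\begin{definition}[\bf Expanding family]\label{def:fam}
Let $I$ be a bounded open interval. A family of solutions $\{u_t\}_{t\in I}$ is \emph{expanding} if $t\mapsto u_t(x)$ is non-decreasing and convex for every $x\in\Omega$. The \emph{pressure}, the \emph{flux measure}, and the \emph{arrival time} are
\[
w_t:=\partial_t^+u_t,\qquad \mu_t:=Lw_t,\qquad T(x):=\sup\{t\in I:u_t(x)=0\},
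\]
where $\partial_t^+$ is the right derivative and $\sup\emptyset:=\inf I$. The \emph{swept region} is $\Sigma:=\{x\in\Omega:T(x)\in I\}$.
\end{definition}

By the comparison principle, the solutions with boundary values $g+t\psi$, where $g,\psi\ge0$, form an expanding family. This is the weak formulation of the Hele-Shaw flow in a medium with permeability $A$ and porosity $f$. The solutions of \eqref{mv} give another example in $\R^n\setminus\{x_0\}$. We shall see that $\mu_t$ is a non-negative measure on $\Gamma(u_t)$ and that $f\one_\Sigma\,dx=\int_I\mu_t\,dt$. Our main result is the following.

\begin{theorem}\label{T1}
Let $A$ be symmetric, let $A$ and $f$ satisfy \eqref{ell}, and let $\{u_t\}_{t\in I}$ be an expanding family. For almost every $x\in\Sigma$ there are a unit vector $e$ and a number $c>0$ such that, with $t=T(x)$ and $\kappa=f(x)/(A(x)e\cdot e)$, we have as $y\to x$
\begin{enumerate}
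\item[(a)] $u_t(y)=\frac{\kappa}{2}\,((y-x)\cdot e)_+^2+o(|y-x|^2)$;
\item[(b)] $w_t(y)=c\,((y-x)\cdot e)_++o(|y-x|)$;
\item[(c)] $T(y)=t-\frac{\kappa}{c}\,(y-x)\cdot e+o(|y-x|)$.
\end{enumerate}
Moreover, for almost every $t\in I$, the measure $\mu_t$ is absolutely continuous with respect to $\HH$ and is carried by a countably $(n-1)$-rectifiable subset of $\Gamma(u_t)$, and \textup{(a)--(c)} hold at $\mu_t$-almost every point.
\end{theorem}

Parts (b) and (c) say that Darcy's law $A\nabla w\cdot\nabla T=-f$ holds pointwise almost everywhere on the moving front. No continuity of the data and no smallness of $\Lambda-1$ are required. Our second result shows that the exceptional part of the free boundary can be very large at all times in an interval.

\begin{theorem}\label{T2}
For every $d<n$ there are $\Lambda\ge2$ and a measurable function $a:\R^n\to\{1,2,\Lambda\}$ with the following property. Let $u\ge0$ solve $\dv(a\nabla u)=\one_{\{u>0\}}$ in a neighborhood of $Q_0=[0,1]^n$, and suppose that
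\[
\tfrac1{10}\le|Q_0\cap\{u>0\}|\le\tfrac25 .
\]
Then the essential boundary of $\{u>0\}$ in $Q_0$ has Hausdorff dimension at least $d$. In particular, so does $\Gamma(u)$, and if $d>n-1$ the set $\{u>0\}$ has infinite perimeter.
\end{theorem}

For the mean value sets the two theorems give the following.

\begin{corollary}\label{cor}
Let $A$ be symmetric and satisfy \eqref{ell} in $\R^n$, and let $x_0\in\R^n$. For almost every $R>0$, the elliptic measure $\omega$ of $D_R(x_0)$ with pole at $x_0$ is absolutely continuous with respect to $\HH$ and is carried by a countably $(n-1)$-rectifiable set, and $\partial D_R(x_0)$ has a tangent plane at $\omega$-almost every point. On the other hand, for every $d<n$ one can choose a scalar $A$ and a point $x_0$ so that $\dim_H\partial D_R(x_0)\ge d$ for all $R$ in an interval.
\end{corollary}

Let us describe the proof of Theorem \ref{T1}. At a Lebesgue point $A$ is close to a constant, but with no rate, and this is not enough to stop a blow-up from rotating. We therefore measure the oscillation of the medium in a weak norm, through the gradient and the flux of harmonic coordinates. These are $L^2$ functions, so a square function estimate in the spirit of Dorronsoro \cite{Do} and Wilson \cite{W} shows that their weak oscillations are square summable over dyadic scales at almost every point. Next we prove an improvement of flatness whose error is \emph{linear} in these oscillations. Here we use correctors and the compactness method of Avellaneda and Lin \cite{AL}; an improvement of flatness in the homogenization setting appears in \cite{AK}. Square summable flatness gives rectifiability by a construction of the type introduced by Toro \cite{To} and David and Toro \cite{DT}. Finally, a discrete form of Hadamard's variational formula bounds the speed of the front, and this yields absolute continuity.

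Section \ref{S2} collects the basic properties of solutions and of expanding families. The square summability of the flatness is obtained in Section \ref{S3}. Section \ref{S4} contains the rectifiability criterion and the bound on the speed. The results stated above are proved in Section \ref{S5}.

\section{Preliminaries}\label{S2}

\subsection{Notation and conventions}

\begin{itemize}
\item Unless we say otherwise, $C$ denotes a constant depending only on $n$ and $\Lambda$, which may change from line to line. Subscripts indicate further dependence. We write $X\approx Y$ if $C^{-1}\le X/Y\le C$.
\item $B_r=B(0,r)$, $|E|$ is the Lebesgue measure of $E$, and $s_+=\max(s,0)$.
\item For an affine function $\ell$ we put $p_\ell:=\frac12(\ell_+)^2$.
\item We write $u^{x,r}(y):=r^{-2}u(x+ry)$. If $u$ is a solution, then $u^{x,r}$ is a solution for the data $A(x+r\,\cdot)$ and $f(x+r\,\cdot)$.
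\item The \emph{flatness} of $u$ in $B(x,r)$ is
\[
\beta_u(x,r):=\inf_{\ell\ \mathrm{affine}}\|u^{x,r}-p_\ell\|_{L^2(B_1)}.
\]
It is continuous in $x$. We let $\Gamma^*(u)$ be the set of $x\in\Gamma(u)$ for which $\sum_k\beta_u(x,2^{-k})^2<\infty$, the sum running over all large $k$.
\end{itemize}

\subsection{Solutions and blow-ups}

Part (a) of the next lemma is Harnack's inequality. Parts (b) and (c) are proved in \cite[Section 3]{BH1}.

\begin{lemma}\label{basic}
Let $u$ be a solution and $B(x,2r)\subset\Omega$. Then
\begin{enumerate}
\item[(a)] $\sup_{B(x,r)}u\le C(u(x)+r^2)$;
\item[(b)] if $x\in\overline{\{u>0\}}$, then $\sup_{B(x,r)}u\ge C^{-1}r^2$;
\item[(c)] $|\Gamma(u)|=0$.
\end{enumerate}
\end{lemma}

A locally bounded sequence of solutions $u_j$, possibly for different data satisfying \eqref{ell}, has a subsequence converging locally uniformly and weakly in $W^{1,2}_\loc$ to some $u_\infty$. By (b), on each compact subset of the interior of $\{u_\infty=0\}$ the functions $u_j$ vanish for large $j$. Hence the sets $\Gamma(u_j)$ accumulate only on $\partial\{u_\infty>0\}$.

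A \emph{blow-up} of $u$ at $x\in\Gamma(u)$ is such a limit of $u^{x,r_j}$ with $r_j\to0$. It satisfies $\sup_{B_r}u_\infty\approx r^2$ for all $r>0$. If $x$ is a Lebesgue point of $A$ and $f$, then $u_\infty$ is a solution in $\R^n$ for the constant data $A(x)$, $f(x)$; the equation on $\{u_\infty=0\}$ holds because $u_\infty\in W^{2,2}_\loc$. We shall use the following result of Caffarelli, see \cite{C2} or \cite{PSU}.

\begin{lemma}\label{caff}
Let $v$ be a solution in $\R^n$ for constant data $A_0,f_0$, with $0\in\Gamma(v)$ and $v(y)\le C|y|^2$. Then $v$ is convex. If $|\{v=0\}|>0$, then the blow-up of $v$ at $0$ is $\frac12(\xi\cdot y)_+^2$ for some $\xi$ with $A_0\xi\cdot\xi=f_0$.
\end{lemma}

\begin{lemma}\label{flat}
For every $\eta>0$ there is $\delta=\delta(n,\Lambda,\eta)>0$ such that, if $u$ is a solution in $B_2$, $0\in\Gamma(u)$, and $\|u-p_\ell\|_{L^2(B_1)}\le\delta$, then $|\ell(0)|\le\eta$ and $|\nabla\ell|\approx1$.
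\end{lemma}

\begin{proof}
Suppose that $\|u_j-p_{\ell_j}\|_{L^2(B_1)}\to0$ and $u_j\to u_\infty$. If $\|\ell_j\|\to\infty$ along a subsequence, then a limit $\ell^*$ of $\ell_j/\|\ell_j\|$ satisfies $p_{\ell^*}=0$ in $B_1$. Thus $\ell^*<0$ in $B_1$, and $p_{\ell_j}=0$ in $B_{1/2}$ for large $j$. This contradicts Lemma \ref{basic}(b). So we may assume that $\ell_j\to\ell$ and $u_\infty=p_\ell$ in $B_1$. Since $\sup_{B_r}p_\ell\approx r^2$ for small $r$, we get $\ell(0)=0$ and $|\nabla\ell|\approx1$.
\end{proof}

\subsection{Expanding families}

Note that $\{u_t>0\}=\{T<t\}$ for $t\in I$. In particular, $T$ is a Borel function.

\begin{lemma}\label{family}
Let $\{u_t\}_{t\in I}$ be an expanding family.
\begin{enumerate}
\item[(a)] If $x\in\Sigma$, then $x\in\Gamma(u_{T(x)})$.
\item[(b)] The function $w_t$ belongs to $W^{1,2}_\loc(\Omega)$, is a continuous solution of $Lw=0$ in $\{u_t>0\}$, and vanishes in the interior of $\{u_t=0\}$. The distribution $\mu_t$ is a non-negative measure supported in $\Gamma(u_t)$. If $B(y,2r)\subset\Omega$, then
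\begin{equation}\label{wbounds}
w_t(y)\le C\Big(\fint_{B(y,r)}w_t^2\Big)^{1/2},\qquad \mu_t(B(y,r))\le Cr^{n-2}\sup_{B(y,2r)}w_t .
\end{equation}
\item[(c)] For every Borel set $Z\subset\Omega$ we have $\int_{Z\cap\Sigma}f\,dx=\int_I\mu_t(Z)\,dt$. For almost every $t$, we have $T=t$ at $\mu_t$-almost every point.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity, the quotients $q_\tau=(u_{t+\tau}-u_t)/\tau$ decrease to $w_t$ as $\tau\downarrow0$, and they are bounded locally uniformly in $(x,t)$. In particular $u_{t+\tau}\to u_t$ locally uniformly. By Lemma \ref{basic}(b), $u_{t+\tau}$ vanishes on any given compact subset of the interior of $\{u_t=0\}$ when $\tau$ is small. This gives (a) and the vanishing of $w_t$.

Since $Lq_\tau=\tau^{-1}f\one_{\{t\le T<t+\tau\}}\ge0$, Caccioppoli's inequality shows that $q_\tau\to w_t$ weakly in $W^{1,2}_\loc$. The rest of (b) follows from the standard estimates for the subsolutions $q_\tau$.

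For $\phi\in C_c^\infty(\Omega)$, the function $t\mapsto\int_{\{T<t\}}\phi f=-\int A\nabla u_t\cdot\nabla\phi$ is locally Lipschitz, with right derivative $\int\phi\,d\mu_t$. Hence $f\one_{\{s\le T<s'\}}\,dx=\int_s^{s'}\mu_t\,dt$ for all $s<s'$ in $I$. Letting $(s,s')$ increase to $I$ gives the first claim in (c). The second follows by using this identity for all rational $s,s'$.
\end{proof}

\section{Square summable flatness at almost every point}\label{S3}

\subsection{A square function estimate}

Let $\mathcal C$ be the class of functions $\psi\in L^2(\R^n)$ which vanish outside $B_1$ and satisfy $\|\psi(\cdot+z)-\psi\|_2\le|z|^{1/2}$ for all $z\in\R^n$. Taking $|z|=2$ shows that $\|\psi\|_2\le1$. If $\psi\in W^{1,2}_0(B_1)$ and $H$ is a half-space or $\R^n$, then
\begin{equation}\label{trace}
\one_H\psi\in C\|\nabla\psi\|_2\cdot\mathcal C .
\end{equation}
Indeed, by the trace inequality, the $L^2$ norm of $\psi$ on a slab of width $2|z|$ is at most $C|z|^{1/2}\|\nabla\psi\|_2$.

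Fix a non-negative $\phi_0\in C_c^\infty(B_1)$ with integral one. For $g\in L^2(\R^n)$ set
\[
\bar g(x,r):=\int g(x+ry)\phi_0(y)\,dy,\qquad
\alpha_g(x,r):=\sup_{\psi\in\mathcal C}\Big|\int\big(g(x+ry)-\bar g(x,r)\big)\psi(y)\,dy\Big| .
\]
This is a variant of the intrinsic square function of \cite{W}. Testing with $\phi_0(2\,\cdot)$ gives
\begin{equation}\label{consec}
|\bar g(x,r/2)-\bar g(x,r)|\le C\alpha_g(x,r).
\end{equation}

\begin{lemma}\label{LP}
For $g\in L^2(\R^n)$ we have $\sum_{k\in\mathbb Z}\int\alpha_g(x,2^{-k})^2\,dx\le C\|g\|_2^2$.
\end{lemma}

\begin{proof}
The integral in the definition of $\alpha_g$ equals $\int g(x+ry)\psi_0(y)\,dy$, where $\psi_0=\psi-\phi_0\int\psi$ has mean zero and belongs to $C\cdot\mathcal C$. Choose a radial $\chi\in C_c^\infty(B_1)$ of mean zero for which Calder\'on's formula $g=\int_0^\infty\chi_s*\chi_s*g\,\frac{ds}s$ holds, with $\chi_s=s^{-n}\chi(\cdot/s)$. The function $\chi_s*\psi_0$ is supported in $B_{1+s}$. Its $L^2$ norm is at most $Cs^{1/2}$ if $s\le1$, and at most $Cs^{-1-n/2}$ if $s\ge1$. Therefore
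\[
\alpha_g(x,r)\le C\int_0^\infty\min(s^{1/2},s^{-1})\Big(\fint_{B(x,(1+s)r)}|\chi_{sr}*g|^2\Big)^{1/2}\frac{ds}{s}.
\]
Apply the Cauchy--Schwarz inequality, integrate in $x$, and sum over $r=2^{-k}$. The lemma follows because $\sum_k\|\chi_{s2^{-k}}*g\|_2^2\le C\|g\|_2^2$ uniformly in $s$, by Plancherel's theorem.
\end{proof}

\subsection{Correctors at almost every point}

When $x$ is fixed we write $A^k(y)=A(x+2^{-k}y)$ and $f^k(y)=f(x+2^{-k}y)$.

\begin{lemma}\label{corr}
There is a set $\mathcal G\subset\Omega$ of full measure, consisting of Lebesgue points of $A$ and $f$, with the following property. For each $x\in\mathcal G$ and all large $k$ there are matrices $\bar A_k\to A(x)$, numbers $\bar f_k\to f(x)$, and numbers $\eps_k\ge0$ such that
\[
\sum_k\eps_k^2<\infty,\qquad|\bar A_{k+1}-\bar A_k|+|\bar f_{k+1}-\bar f_k|\le\eps_k,\qquad
\sup_{\psi\in\mathcal C}\Big|\int(f^k-\bar f_k)\psi\Big|\le\eps_k .
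\]
Moreover, for each $\xi\in\R^n$ there is $\varphi\in W^{1,2}(B_1)$ such that $F:=A^k(\xi+\nabla\varphi)$ satisfies
\[
\dv F=0\ \text{ in }B_1,\qquad\|\varphi\|_{L^2(B_1)}\le\eps_k|\xi|,\qquad
\sup_{\psi\in\mathcal C}\Big|\int(F-\bar A_k\xi)\psi\Big|\le\eps_k|\xi| .
\]
\end{lemma}

\begin{proof}
For each ball $B\Subset\Omega$ with rational center and radius, let $U^i$ solve $LU^i=0$ in $B$ with $U^i-y_i\in W_0^{1,2}(B)$. Let $\mathbf M_B$ be the matrix with columns $\nabla U^1,\dots,\nabla U^n$, and let $\mathbf N_B=A\mathbf M_B$. We extend both by zero. Testing with $U^i-y_i$ gives, for every constant matrix $A_0$,
\[
\int_B|\mathbf M_B-\mathrm{Id}|^2\le C\int_B|A-A_0|^2 .
\]
Let $Z$ be the set of $x$ such that $\det\mathbf M_B(x)=0$ for all these balls $B$ containing $x$. Then $|Z|=0$. Otherwise, take a density point of $Z$ which is a Lebesgue point of $A$, and balls $B$ shrinking to it. The average of $|\mathbf M_B-\mathrm{Id}|^2$ over $B$ tends to zero, while $|\mathbf M_B-\mathrm{Id}|\ge1$ on $Z\cap B$, which is absurd.

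By this and Lemma \ref{LP}, almost every $x$ lies in a ball $B$ with the following properties, where $\mathbf M=\mathbf M_B$ and $\mathbf N=\mathbf N_B$. The point $x$ is a Lebesgue point of $A,f,\mathbf M,\mathbf N$, the matrix $\mathbf M(x)$ is invertible, $\mathbf N(x)=A(x)\mathbf M(x)$, and the sequence
\[
\alpha_k:=(\alpha_{\mathbf M}+\alpha_{\mathbf N}+\alpha_{f\one_B})(x,2^{-k})
\]
is square summable. Let $\bar{\mathbf M}_k,\bar{\mathbf N}_k,\bar f_k$ be the corresponding averages at $(x,2^{-k})$, and put $\bar A_k=\bar{\mathbf N}_k\bar{\mathbf M}_k^{-1}$. Given $\xi$, let
\[
\varphi(y)=2^k(\bar{\mathbf M}_k^{-1}\xi)\cdot U(x+2^{-k}y)-\xi\cdot y+\text{const},
\]
normalized to have mean zero in $B_1$. Then $\dv F=0$, and, with $\mathbf M$ and $\mathbf N$ evaluated at $x+2^{-k}y$,
\[
\nabla\varphi=(\mathbf M-\bar{\mathbf M}_k)\bar{\mathbf M}_k^{-1}\xi,\qquad F-\bar A_k\xi=(\mathbf N-\bar{\mathbf N}_k)\bar{\mathbf M}_k^{-1}\xi .
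\]
Ne\v{c}as' inequality \cite{N} for functions of mean zero states that $\|\varphi\|_{L^2(B_1)}\le C\|\nabla\varphi\|_{W^{-1,2}(B_1)}$. By \eqref{trace} the right-hand side is at most $C_x\alpha_k|\xi|$. In view of \eqref{consec}, all the claims hold with $\eps_k=C_x\alpha_k$.
\end{proof}

\subsection{Improvement of flatness}

We emphasize that in the next result the set $\mathcal G$ does not depend on the solution.

\begin{proposition}\label{dich}
Let $x\in\mathcal G$, and let $u$ be a solution with $x\in\Gamma(u)$. Suppose that $\{u>0\}$ does not have density one at $x$. Then $x\in\Gamma^*(u)$, and every blow-up of $u$ at $x$ has the form $\frac12(\xi\cdot y)_+^2$ with $A(x)\xi\cdot\xi=f(x)$.
\end{proposition}

\begin{proof}
Write $u^k=u^{x,2^{-k}}$. For large $k$ define
\[
E_k:=\min\big\{\|u^k-p_\ell\|_{L^2(B_1)}:\ \ell\text{ affine},\ \bar A_k\nabla\ell\cdot\nabla\ell=\bar f_k\big\},
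\]
and let $\ell_k$ be a minimizer, with gradient $\xi_k$. Let $m\ge1$ be an integer to be chosen, and put $\hat\eps_k=\eps_k+\dots+\eps_{k+m-1}$. Suppose that $\ell$ is affine, that $|\ell(0)|+|\nabla\ell|\le C$, and that $D:=|\bar A_k\nabla\ell\cdot\nabla\ell-\bar f_k|$ is small. Rescaling $\ell$ and multiplying it by a factor $1+O(D+\hat\eps_k)$ produces a competitor for $E_{k+i}$. Thus
\begin{equation}\label{rescale}
E_{k+i}\le2^{i(2+n/2)}\|u^k-p_\ell\|_{L^2(B_{2^{-i}})}+C_m(D+\hat\eps_k),\qquad1\le i\le m .
\end{equation}
When $E_k$ is small, Lemma \ref{flat} allows us to take $\ell=\ell_k$, and we get
\begin{equation}\label{crude}
E_{k+i}\le C_m(E_k+\hat\eps_k),\qquad 1\le i\le m.
\end{equation}
We claim that for a suitable $m=m(n,\Lambda)$ there is $\delta>0$, which may depend on $x$ and $u$, such that
\begin{equation}\label{decay}
k\ge\delta^{-1},\quad E_k\le\delta\qquad\Longrightarrow\qquad E_{k+m}\le\tfrac12E_k+\delta^{-1}\hat\eps_k .
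\end{equation}
Suppose not. By \eqref{crude}, there is a sequence of indices $k\to\infty$ along which
\begin{equation}\label{contra}
0<E_k\to0,\qquad\hat\eps_k=o(E_k),\qquad E_{k+m}>\tfrac12E_k .
\end{equation}
All limits in Steps 1 and 2 are taken along subsequences of it. By Lemma \ref{flat}, we may assume that $\ell_k(0)\to0$ and $\xi_k\to\xi$, where $A(x)\xi\cdot\xi=f(x)$. Then $u^k\to\frac12(\xi\cdot y)_+^2$ locally uniformly in $B_1$. Put $H_k=\{\ell_k>0\}$ and $H=\{\xi\cdot y>0\}$.

\medskip
\noindent\textbf{Step 1:} An energy estimate. Let $\varphi_k$ and $F_k$ be given by Lemma \ref{corr} for the vector $\xi_k$, and set
\[
\tilde p_k:=p_{\ell_k}+\varphi_k\,(\ell_k)_+,\qquad v_k:=u^k-\tilde p_k .
\]
Then $\|v_k\|_{L^2(B_1)}\le E_k+C\eps_k\le2E_k$, and
\[
A^k\nabla\tilde p_k=(\ell_k)_+F_k+\varphi_k\one_{H_k}A^k\xi_k .
\]
Let $\psi\in W_0^{1,2}(B_1)$. Since $\int F_k\cdot\nabla((\ell_k)_+\psi)=0$, we obtain
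\begin{equation}\label{veq}
\int A^k\nabla v_k\cdot\nabla\psi+\int f^k\big(\one_{\{u^k>0\}}-\one_{H_k}\big)\psi
=\int_{H_k}(F_k\cdot\xi_k-f^k)\psi-\int_{H_k}\varphi_kA^k\xi_k\cdot\nabla\psi .
\end{equation}
The normalization of $\ell_k$ gives
\[
F_k\cdot\xi_k-f^k=(F_k-\bar A_k\xi_k)\cdot\xi_k-(f^k-\bar f_k).
\]
By \eqref{trace} and Lemma \ref{corr}, the right-hand side of \eqref{veq} is therefore bounded in absolute value by $C\eps_k\|\nabla\psi\|_2$.

Consider now the product $(\one_{\{u^k>0\}}-\one_{H_k})v_k$. Outside $H_k$ it equals $u^k$. On $H_k\cap\{u^k>0\}$ it vanishes. On $H_k\cap\{u^k=0\}$ it equals $\frac12\ell_k^2+\varphi_k\ell_k\ge-\frac12\varphi_k^2$. Take $\psi=\zeta^2v_k$ in \eqref{veq}, with $\zeta$ a cutoff equal to one on $B_{3/4}$. We conclude that
\begin{equation}\label{energy}
\int_{B_{3/4}}|\nabla v_k|^2+\int_{B_{3/4}\setminus H_k}u^k\le C\big(\|v_k\|_2^2+\eps_k^2\big)\le CE_k^2 .
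\end{equation}

\medskip
\noindent\textbf{Step 2:} Linearization. By \eqref{energy}, $v_k/E_k$ converges weakly in $W^{1,2}(B_{3/4})$, and strongly in $L^2(B_{3/4})$, to some $v$ with $\|v\|_2\le2$. Since $v_k=u^k$ outside $H_k$, the second term in \eqref{energy} shows that $v=0$ in $B_{3/4}\setminus H$.

If $\psi\in C_c^\infty(B_{3/4}\cap H)$, the second integral in \eqref{veq} vanishes for large $k$. Also $A^k\to A(x)$ in $L^2(B_1)$. Dividing \eqref{veq} by $E_k$ we find that $\dv(A(x)\nabla v)=0$ in $B_{3/4}\cap H$. Hence $v$ is smooth up to $\partial H$, and its second order Taylor polynomial at $0$ vanishes on $\partial H$. So there is an affine function $\lambda$, with coefficients bounded by $C$, such that
\[
|v(y)-(\xi\cdot y)_+\lambda(y)|\le C|y|^3\quad\text{in }B_{1/2},\qquad A(x)\xi\cdot\nabla\lambda=0 .
\]
The last identity is the equation for $v$ at the origin.

Put $\ell_k'=\ell_k+E_k\lambda$. Then $\bar A_k\nabla\ell_k'\cdot\nabla\ell_k'-\bar f_k=o(E_k)$, and
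\[
p_{\ell_k'}=p_{\ell_k}+E_k(\ell_k)_+\lambda+O(E_k^2)\quad\text{uniformly in }B_1.
\]
Consequently $(u^k-p_{\ell'_k})/E_k\to v-(\xi\cdot y)_+\lambda$ in $L^2(B_{1/2})$. Using \eqref{rescale} with $\ell=\ell'_k$ and $i=m$, we obtain $\limsup E_{k+m}/E_k\le C2^{-m}$. If $m$ is chosen so that $C2^{-m}\le\frac14$, this contradicts \eqref{contra}. We have proved \eqref{decay}.

\medskip
\noindent\textbf{Step 3:} Iteration. By hypothesis, some blow-up $u_\infty$ of $u$ at $x$ has a contact set of positive measure. By Lemma \ref{caff} and a diagonal argument, $u$ has a blow-up $\frac12(\xi\cdot y)_+^2$ with $A(x)\xi\cdot\xi=f(x)$. As this function is homogeneous, it is also a limit along dyadic radii. Thus $\liminf_kE_k=0$.

Choose $k_0\ge\delta^{-1}$ with $E_{k_0}\le\delta$, so large that $\hat\eps_k\le\delta^2/2$ for $k\ge k_0$. Then \eqref{decay} applies to all the indices $k_0+jm$, $j\ge0$, and gives $\sum_jE_{k_0+jm}^2<\infty$. By \eqref{crude}, $\sum_kE_k^2<\infty$. Since $\beta_u(x,2^{-k})\le E_k$, we have $x\in\Gamma^*(u)$. Finally, $E_k\to0$ and Lemma \ref{flat} show that all blow-ups have the stated form.
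\end{proof}

In an expanding family the hypothesis of Proposition \ref{dich} holds almost everywhere. This follows from the next observation, because $\{u_{T(x)}>0\}=\{T<T(x)\}$.

\begin{lemma}\label{dens}
The set of $x\in\Sigma$ at which $\{T<T(x)\}$ has density one is a null set.
\end{lemma}

\begin{proof}
Let $S$ be a bounded measurable subset of this set. Let $J(r)$ be the measure of
\[
\{(x,y)\in S\times S:\ |x-y|<r,\ T(y)<T(x)\}.
\]
By symmetry $J(r)\le\frac12|S||B_r|$. By Lebesgue's density theorem and dominated convergence, $J(r)/|B_r|\to|S|$ as $r\to0$. Hence $|S|=0$.
\end{proof}

\section{Rectifiability and the speed of the front}\label{S4}

\subsection{A rectifiability criterion}

The next lemma is a simple case of the constructions in \cite{To,DT}. The points of the set are only required to be close to the planes, and square summability is only required of the distances between planes. We include the short proof. Set $r_k=2^{-k}$.

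\begin{lemma}\label{reif}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $K\subset\R^n$ be compact with $\diam K\le1$. Suppose that for each $x\in K$ and $k\ge0$ there are an affine function $d_{x,k}$ with $|\nabla d_{x,k}|=1$, and a number $b_k(x)\ge0$, such that
\begin{enumerate}
\item[(i)] $|d_{x,k}(x)|\le\eta_0r_k$;
\item[(ii)] $|d_{x',k'}-d_{x,k}|\le b_k(x)r_k$ in $B(x,10r_k)$, whenever $x'\in K\cap B(x,10r_k)$ and $k'\in\{k,k+1\}$;
\item[(iii)] $\sum_kb_k(x)^2\le\eta_0^2$.
\end{enumerate}
Then there is a bi-Lipschitz embedding of $K$ into $\R^{n-1}$.
\end{lemma}

\begin{proof}
For each $k$ choose a maximal $r_k$-separated set $\{z_j\}\subset K$. Take smooth functions $\theta_j\ge0$, supported in $B(z_j,6r_k)$, such that $\sum_j\theta_j=1$ within distance $4r_k$ of $K$ and $\sum_j|\nabla\theta_j|\le C/r_k$. With $d_j=d_{z_j,k}$, define
\[
\pi_k(z):=z-\sum_j\theta_j(z)\,d_j(z)\nabla d_j .
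\]
Let $x\in K$, and let $\Pi$ be the orthogonal projection onto $\{d_{x,k}=0\}$. In $B(x,4r_k)$ only indices with $|z_j-x|<10r_k$ contribute, so (ii) gives
\begin{equation}\label{proj}
|\pi_k-\Pi|\le Cb_k(x)r_k,\qquad|\nabla(\pi_k-\Pi)|\le Cb_k(x)\qquad\text{in }B(x,4r_k).
\end{equation}

Fix $m$. For $x\in K$ set $x^{m+1}=x$ and $x^k=\pi_k(x^{k+1})$ for $0\le k\le m$. Since $\Pi$ is $1$-Lipschitz, (i) and \eqref{proj} give $|x^k-x|\le|x^{k+1}-x|+C\eta_0r_k$. By downward induction, $|x^k-x|\le C\eta_0r_k$.

Let $x,y\in K$ satisfy $r_i/2<|x-y|\le r_i$ with $0\le i\le m$. Write $D_k=|x^k-y^k|$ and $b_k=b_k(x)$. If $\eta_0$ is small, then $D_i,D_{i+1}\in[r_i/4,2r_i]$, and $x^{k+1},y^{k+1}\in B(x,4r_k)$ for all $k\le i$. For these $k$, \eqref{proj} yields
\begin{equation}\label{tang}
|d_{x,k}(x^k)|+|d_{x,k}(y^k)|\le Cb_kr_k,\qquad|\nabla d_{x,k}\cdot(x^k-y^k)|\le Cb_kD_{k+1}.
\end{equation}
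We claim that
\begin{equation}\label{quad}
D_k^2=\big(1+O(b_k^2+b_{k+1}^2)\big)D_{k+1}^2,\qquad 0\le k<i .
\end{equation}
Arguing by downward induction, we may assume that $D_{k+2}\le8D_{k+1}$. Put $z=x^{k+1}$, $z'=y^{k+1}$, and $b=b_k+b_{k+1}$. By \eqref{tang} at level $k+1$ and (ii), every contributing index $j$ satisfies
\[
|d_j(z)|\le Cbr_k,\qquad|\nabla d_j\cdot(z-z')|\le Cb|z-z'| .
\]
Now $\pi_k(z)-\pi_k(z')=z-z'-\sum_jc_j\nabla d_j$, where
\[
c_j=(\theta_j(z)-\theta_j(z'))\,d_j(z)+\theta_j(z')\,\nabla d_j\cdot(z-z').
\]
Thus $\sum_j|c_j|\le Cb|z-z'|$, and expanding the square gives \eqref{quad}.

By \eqref{quad} and (iii), $D_0\approx|x-y|$. Fix $x_*\in K$, and let $\Phi_m(x)$ be the orthogonal projection of $x^0$ onto $\{d_{x_*,0}=0\}$. By \eqref{tang} and (ii), the vector $x^0-y^0$ makes an angle $O(\eta_0)$ with this hyperplane. Hence $|\Phi_m(x)-\Phi_m(y)|\approx|x-y|$ whenever $|x-y|>r_m$. The maps $\Phi_m$ are uniformly bounded, and any pointwise cluster point of them is the required embedding.
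\end{proof}

\begin{proposition}\label{rect}
For every solution $u$, the set $\Gamma^*(u)$ is a countable union of compact sets, each of which has a bi-Lipschitz embedding into $\R^{n-1}$.
\end{proposition}

\begin{proof}
Let $\delta>0$ be small. The set $\Gamma^*(u)$ is a countable union of compact sets $K$ of the following kind: for some dyadic number $\rho\ge\diam K$ and all $x\in K$, we have $B(x,2^9\rho)\subset\Omega$ and
\[
\sum_{k\ge0}\beta_u(x,2^7\rho r_k)^2\le\delta^2 .
\]
By scaling we may assume that $\rho=1$.

For $x\in K$, let $\ell_{x,k}$ minimize $\|u-p_\ell\|_{L^2(B(x,32r_k))}$ among affine functions. By Lemma \ref{flat} a minimizer exists and, if $\delta$ is small, $|\nabla\ell_{x,k}|\approx1$ and $d_{x,k}:=\ell_{x,k}/|\nabla\ell_{x,k}|$ satisfies (i) in Lemma \ref{reif}.

Let $x',k'$ be as in (ii), write $\ell'=\ell_{x',k'}$, and let $\ell$ be a minimizer for the ball $B(x,2^7r_k)$. This ball contains $B'=B(x',32r_{k'})$. By the minimality of $\ell'$,
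\[
\|p_{\ell'}-p_\ell\|_{L^2(B')}\le2\|u-p_\ell\|_{L^2(B')}\le C\beta_u(x,2^7r_k)\,r_k^{2+n/2}.
\]
There is a ball of radius comparable to $r_k$ inside $B'$ on which $\ell'\ge r_k/C$. On this ball $|\ell|+|\ell'|\le Cr_k$, and therefore $|p_{\ell'}-p_\ell|\ge C^{-1}r_k|\ell'-\ell|$. All norms on affine functions are equivalent, so
\[
|\ell'-\ell|\le C\beta_u(x,2^7r_k)\,r_k\quad\text{in }B(x,10r_k).
\]
This applies in particular to $\ell'=\ell_{x,k}$. After normalizing the gradients we obtain (ii) with $b_k(x)=C\beta_u(x,2^7r_k)$. Condition (iii) holds if $\delta$ is small, and Lemma \ref{reif} finishes the proof.
\end{proof}

\subsection{The speed of the front}

The next estimate is a discrete version of Hadamard's formula for the variation of capacity. Its proof relies on the symmetry of $A$ and on the convexity in Definition \ref{def:fam}.

\begin{lemma}\label{speed}
Let $\{u_t\}_{t\in I}$ be an expanding family. For almost every $x\in\Sigma$,
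\[
\liminf_{r\to0}r^{1-n}\mu_{T(x)}(B(x,r))<\infty .
\]
\end{lemma}

\begin{proof}
Let $t=T(x)$. By convexity $\tau w_t\le u_{t+\tau}$. Then \eqref{wbounds} and Lemma \ref{basic}(a) give, for small $\tau$,
\[
\tau^{1-n}\mu_t(B(x,\tau))\le C\tau^{-2}\sup_{B(x,2\tau)}u_{t+\tau}\le C\big(\tau^{-2}u_{t+\tau}(x)+1\big).
\]
By Fatou's lemma it suffices to show that, for each ball $B$ with $2B\Subset\Omega$ and each $[s,s']\subset I$,
\begin{equation}\label{had}
\int_{B\cap\{s\le T<s'\}}u_{T(x)+\tau}(x)\,dx=O(\tau^2)\quad\text{as }\tau\to0 .
\end{equation}

Write $\mathcal E(\phi,\psi)=\int_{2B}A\nabla\phi\cdot\nabla\psi$. For a measurable set $K\subset B$, let $P_K$ minimize $\mathcal E(\phi,\phi)$ among $\phi\in W^{1,2}_0(2B)$ with $\phi\ge1$ a.e.\ on $K$. We recall its standard properties.
\begin{itemize}
\item $0\le P_K\le1$, and $P_K=1$ a.e.\ on $K$.
\item $\mathcal E(P_K,\psi)\ge0$ if $\psi\in W_0^{1,2}(2B)$ and $\psi\ge0$ a.e.\ on $K$. In particular, $P_K$ is a supersolution, and $\mathcal E(P_K,\psi)=0$ if $\psi=0$ a.e.\ on $K$.
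\item $P_K\le h$ for every non-negative supersolution $h\in W^{1,2}(2B)$ with $h\ge1$ a.e.\ on $K$, as one sees by testing with $(P_K-h)_+$.
\end{itemize}

Let $t_j=s+j\tau$, where $j\ge0$ and $t_j<s'+2\tau$. There is $M$, independent of small $\tau$, such that the functions $v_j:=(u_{t_{j+1}}-u_{t_j})/(M\tau)$ take values in $[0,1]$ on $2B$. Put
\[
K_j=B\cap\{u_{t_j}=0\},\qquad S_j=K_j\setminus K_{j+1},\qquad P_j=P_{K_j},\qquad c_j=\mathcal E(P_j,P_j).
\]
Then $P_{j+2}\le P_j$ and $c_j\le\mathcal E(P_B,P_B)$. Since $1-v_{j+1}$ is a non-negative supersolution equal to one on $K_{j+2}$, we have $P_{j+2}\le1-v_{j+1}$. Hence
\[
v_{j+1}\le P_j-P_{j+2}\quad\text{a.e.\ on }S_j.
\]

The function $h=\min(1-v_j,P_B)$ is a supersolution in $W_0^{1,2}(2B)$, and it equals $1-v_j$ in $B$. Thus $-Lh\ge(M\tau)^{-1}f\one_{S_j}$. Since $h\le P_j$ on $K_j$, we have $\mathcal E(h,P_j)\le c_j$. Since $h=P_{j+2}=1$ on $K_{j+2}$, we have $\mathcal E(h,P_{j+2})=c_{j+2}$. It follows that
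\[
\int_{S_j}f\,v_{j+1}\le\int_{S_j}f\,(P_j-P_{j+2})\le M\tau\,\mathcal E(h,P_j-P_{j+2})\le M\tau\,(c_j-c_{j+2}).
\]
For $x\in S_j$, convexity gives
\[
u_{T(x)+\tau}(x)\le u_{t_{j+2}}(x)=M\tau(v_j+v_{j+1})(x)\le2M\tau\,v_{j+1}(x).
\]
Summing over the indices with $t_j<s'$, we bound the integral in \eqref{had} by $4\Lambda M^2\tau^2\mathcal E(P_B,P_B)$.
\end{proof}

\section{Proof of the main results}\label{S5}

\subsection{Proof of Theorem \ref{T1}}

\noindent\textbf{Step 1:} The flux measure. Combine Proposition \ref{dich} and Lemmas \ref{dens} and \ref{speed} with Lemma \ref{family}. For almost every $t$, at $\mu_t$-almost every $x$ the following hold:
\begin{itemize}
\item $T(x)=t$ and $x\in\mathcal G\cap\Gamma^*(u_t)$;
\item all blow-ups of $u_t$ at $x$ are of the form $\frac12(\xi\cdot y)_+^2$ with $A(x)\xi\cdot\xi=f(x)$;
\item $\liminf_{r\to0}r^{1-n}\mu_t(B(x,r))<\infty$.
\end{itemize}
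Fix such a $t$. By Proposition \ref{rect}, $\mu_t$ is carried by countably many compact sets $K$ with bi-Lipschitz embeddings $\Phi:K\to\R^{n-1}$. The push-forward $\nu$ of $\mu_t|_K$ by $\Phi$ has finite lower derivative with respect to Lebesgue measure at $\nu$-almost every point. Such a measure is absolutely continuous \cite[Theorem 2.12]{Ma}. Therefore $\mu_t=\theta\,\HH|_{\Gamma^*(u_t)}$ for some density $\theta$, and $\Gamma^*(u_t)$ is countably rectifiable.

Radon measures of this form have approximate tangent planes \cite[Theorem 2.83]{AFP}. That is, for $\mu_t$-almost every $x$ we have $0<\theta(x)<\infty$, and there is a hyperplane $P$ through the origin with
\begin{equation}\label{tan}
r^{1-n}\mu_t(x+r\,\cdot)\rightharpoonup\theta(x)\,\HH|_P\qquad\text{as }r\to0 .
\end{equation}
In Steps 2 and 3 we fix a point $x$ with all these properties.

\medskip
\noindent\textbf{Step 2:} Proof of (a). Suppose that $u_t^{x,r_j}\to\frac12(\xi\cdot y)_+^2$. The rescaled free boundaries accumulate only on $\xi^\perp$, and they support the measures in \eqref{tan}. Hence $P=\xi^\perp$. Together with $A(x)\xi\cdot\xi=f(x)$, this leaves at most two blow-ups. The set of blow-ups is connected, being the limit set of the continuous and relatively compact curve $r\mapsto u_t^{x,r}$. So the blow-up is unique, and (a) holds with $e=\xi/|\xi|$.

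\medskip
\noindent\textbf{Step 3:} Proof of (b). Let $W_r(y)=r^{-1}w_t(x+ry)$ and $m(r)=(\fint_{B_1}W_r^2)^{1/2}$. The function $W_r$ is a non-negative subsolution for $A(x+r\,\cdot)$, and its Riesz measure is the left-hand side of \eqref{tan}. By (a), it vanishes on any given compact subset of $\{y\cdot e<0\}$ when $r$ is small.

We first show that $m$ is bounded near $0$. Otherwise, for a small fixed $r_0$, there are $r_j\to0$ such that $m(r_j)\to\infty$ and $m(r)\le m(r_j)$ for $r_j\le r\le r_0$. By Caccioppoli's inequality, a subsequence of $W_{r_j}/m(r_j)$ converges weakly in $W^{1,2}_\loc(\R^n)$ and strongly in $L^2_\loc(\R^n)$ to some $W\not\equiv0$. By \eqref{tan}, $\dv(A(x)\nabla W)=0$ in $\R^n$. But $W$ vanishes on a half-space, which contradicts analyticity.

Thus the functions $W_r$ are bounded in $W^{1,2}_\loc$. Any limit $W$ vanishes on $\{y\cdot e<0\}$ and solves $\dv(A(x)\nabla W)=\theta(x)\HH|_{e^\perp}$. The function $c\,(y\cdot e)_+$, with $c=\theta(x)/(A(x)e\cdot e)$, has the same two properties. By analyticity it equals $W$. Hence $W_r\to c\,(y\cdot e)_+$ in $L^2_\loc$.

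The convergence is locally uniform in $\{y\cdot e>0\}$, by (a) and the De Giorgi--Nash theorem. If $|y|\le1$ and $y\cdot e\le\rho$, where $0<\rho<1$, the first bound in \eqref{wbounds} gives $W_r(y)\le Cc\rho+o(1)$. Since $\rho$ is arbitrary, the convergence is uniform in $B_1$, and this is (b).

The set of $x\in\Sigma$ at which (a) and (b) hold is Borel, since together they are equivalent to the $L^2_\loc$ convergence of the rescaled functions. By Lemma \ref{family}(c), it has full Lebesgue measure in $\Sigma$.

\medskip
\noindent\textbf{Step 4:} Proof of (c). By the theorems of Lusin and Egorov, almost all of $\Sigma$ is covered by countably many compact sets $G$ on which $e,\kappa,c$ are continuous and the rescalings in (a) and (b) converge uniformly, in $C(\overline{B_{10}})$ and $L^2(B_{10})$ respectively. Let $x$ be a density point of such a set $G$, and let $e,\kappa,c$ be the values at $x$. Fix a small $\delta>0$ and let $r\to0$. The constants in this step may depend on $x$, but not on $\delta$.

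Let $B^r=B(x+4re,r)$. The function $g(s)=\fint_{B^r}u_s$ is convex, with right derivative $g'(s)=\fint_{B^r}w_s$. For $z\in G\cap B(x,2r)$ put $\zeta(z)=4r-(z-x)\cdot e\in(2r,6r)$. Then, uniformly in $z$,
\[
g(T(z))=\frac\kappa2\Big(\zeta(z)^2+\frac{r^2}{n+2}\Big)+o(r^2),\qquad g'(T(z))=c\,\zeta(z)+o(r).
\]
Let $z,z'$ be two such points with $|z-z'|\le\delta r$. By convexity, $g(T(z'))-g(T(z))$ equals $T(z')-T(z)$ times a number between $g'(T(z))$ and $g'(T(z'))$. Hence, for small $r$,
\[
T(z')-T(z)=\frac\kappa c\,\big(\zeta(z')-\zeta(z)\big)+O(\delta^2r).
\]
Since $x$ is a density point, every $z\in G\cap B(x,3r/2)$ can be joined to $x$ by a chain of $O(1/\delta)$ such pairs. Therefore
\begin{equation}\label{Tlin}
T(z)=T(x)-\frac\kappa c\,(z-x)\cdot e+O(\delta r).
\end{equation}

Now let $y\in B(x,r)$ be arbitrary. Choose $z_1,z_2\in G$ within distance $\delta r/4$ of $y-\delta re$ and $y+\delta re$, respectively. By (a) at $z_1$, we have $u_{T(z_1)}(y)>0$. By (a) at $z_2$, we have $u_{T(z_2)}=o(r^2)$ in $B(y,\delta r/4)$, so $u_{T(z_2)}(y)=0$ by Lemma \ref{basic}(b). Thus $T(z_2)\le T(y)<T(z_1)$, and \eqref{Tlin} holds with $y$ in place of $z$. As $\delta$ is arbitrary, (c) follows.

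A last application of Lemma \ref{family}(c) shows that (a)--(c) hold $\mu_t$-almost everywhere for almost every $t$. \qed

\subsection{Proof of Theorem \ref{T2}}

Put $\epsilon=1/(1000n)$. We shall choose a large even integer $N$ and then a large $\Lambda$. In this proof $C$ depends only on $n$, and not on $\Lambda$.

\medskip
\noindent\textbf{Step 1:} The coefficient. For a closed cube $Q$ of side $l$, let $Q^\circ=(1-\epsilon)Q$ be the concentric cube. Divide $Q^\circ$ into $N^n$ equal cubes and shrink each of them about its center by the factor $1-\epsilon$. The resulting cubes are the \emph{children} of $Q$, and they have side $l'=(1-\epsilon)^2l/N$. Give half of them the type $\gamma=1$ and the other half the type $\gamma=2$.

Start from $Q_0$, with type $1$, and iterate. For each cube $Q$ of the construction, let $a$ equal the type $\gamma_Q$ on the \emph{shell} $Q\setminus Q^\circ$. Let $a=\Lambda$ on the \emph{frame} $V_Q$, which is the interior of $Q^\circ$ minus the children. The frame is a connected Lipschitz domain. Shells and frames cover almost all of $Q_0$, and we set $a=1$ elsewhere.

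Write $\sigma_Q=|Q\cap\{u>0\}|/|Q|$. Let $\phi_Q$ equal $1$ on $Q^\circ$, vanish outside $Q$, and be harmonic in the shell. Its flux through each of $\partial Q$ and $\partial Q^\circ$ is a positive measure of mass $\kappa_nl^{n-2}$, where $\kappa_n>0$ depends only on $n$. These measures act boundedly on traces of $W^{1,2}$ functions. Let $U_Q^+$ and $U_Q^-$ be the averages of $u$ over $\partial Q$ and $\partial Q^\circ$ with respect to them. Testing the equation with $\phi_Q$ gives
\[
\int_{\{u>0\}}\phi_Q=\gamma_Q\kappa_nl^{n-2}(U_Q^+-U_Q^-).
\]
Therefore
\begin{equation}\label{ohm}
\big|\sigma_Q-\gamma_Q\kappa_nl^{-2}(U_Q^+-U_Q^-)\big|\le n\epsilon,\qquad U_Q^+\le U_Q^-+Cl^2 .
\end{equation}

\medskip
\noindent\textbf{Step 2:} Cubes which meet the contact set. Suppose that $u$ vanishes at some point of $Q^\circ$, and let $Q^*=(1-\epsilon/2)Q$. Let $h\in W_0^{1,2}(Q^*)$ solve $\dv(a\nabla h)=-1$. Stampacchia's $L^\infty$ estimate \cite{St} uses only the lower bound $a\ge1$, and gives $h\le Cl^2$. Since $u+h$ is a supersolution, $\min_{\partial Q^*}u\le Cl^2$.

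In the shell we have $|\Delta u|\le1$. Harnack's inequality along $\partial Q^*$ and the maximum principle thus give $u\le Cl^2$ in $Q^*$. Caccioppoli's inequality, with a cutoff whose gradient is supported in $Q^*\setminus Q^\circ$, gives
\[
\Lambda\int_{V_Q}|\nabla u|^2\le Cl^{n+2}.
\]
By the Poincar\'e and trace inequalities in $V_Q$, we conclude that for every child $Q'$ of $Q$
\begin{equation}\label{node}
U_Q^-\le Cl^2,\qquad|U_{Q'}^+-U_Q^-|\le C_N\Lambda^{-1/2}(l')^2 .
\end{equation}

Suppose now that $\sigma_Q\le9/10$. The cubes $(Q')^\circ$, with $Q'$ a child of $Q$, cover a fraction at least $1-3n\epsilon>9/10$ of $Q$. So $u$ vanishes at some point of one of them. Apply \eqref{node} to $Q$ and to that child, and apply the second bound in \eqref{ohm} to the child. We get
\[
U_Q^-\le(C+C_N\Lambda^{-1/2})(l')^2.
\]
Since $l'\le l/N$, we can take $N$ large and then $\Lambda$ large so that, for every $Q$ and every child $Q'$,
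\begin{equation}\label{small}
\sigma_Q\le\tfrac9{10}\quad\Longrightarrow\quad 2\kappa_nU_Q^-\le\epsilon\, l^2\quad\text{and}\quad2\kappa_n|U_{Q'}^+-U_Q^-|\le\epsilon\,(l')^2 .
\end{equation}

\medskip
\noindent\textbf{Step 3:} Active cubes. Call $Q$ \emph{active} if $\frac1{10}\le\sigma_Q\le\frac25$. We claim that every active cube has at least $N^n/2$ active children.

Let $Q$ be active and put $s=\kappa_nU_Q^-/(l')^2$. Let $Q'$ be a child of type $\gamma$. We apply \eqref{ohm} to $Q'$, and \eqref{small} to $Q$ and, when $\sigma_{Q'}\le0.9$, to $Q'$. Since $U_{Q'}^-\ge0$ and $(n+2)\epsilon\le0.002$, we obtain
\[
\min(0.9,\ \gamma s-0.002)\le\sigma_{Q'}\le\gamma s+0.002 .
\]
Also, $\sigma_Q$ differs from the mean of the numbers $\sigma_{Q'}$ by at most $2n\epsilon=0.002$.

If $s\ge0.44$, this mean exceeds $0.6$, which contradicts $\sigma_Q\le0.4$. So $s<0.44$, and $|\sigma_{Q'}-\gamma s|\le0.002$ for all children. Then $|\sigma_Q-\frac32s|\le0.004$, and hence
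\[
\Big|\sigma_{Q'}-\frac{2\gamma}{3}\sigma_Q\Big|\le0.01 .
\]
If $\sigma_Q\le\frac15$, all children of type $2$ are active. If $\sigma_Q>\frac15$, all children of type $1$ are active. This proves the claim.

By hypothesis $Q_0$ is active. Selecting $N^n/2$ active children at each step, we obtain a Cantor set with ratio $(1-\epsilon)^2/N$ and uniformly separated children. By the mass distribution principle its Hausdorff dimension is at least
\[
\frac{\log(N^n/2)}{\log\big(N/(1-\epsilon)^2\big)},
\]
which exceeds $d$ if $N$ is large. Each point of this set lies in arbitrarily small active cubes, so both $\{u>0\}$ and its complement have positive upper density there. The Cantor set is therefore contained in the essential boundary of $\{u>0\}$. Finally, the essential boundary of a set of finite perimeter has finite $\HH$ measure \cite[Section 3.5]{AFP}. \qed

\subsection{Proof of Corollary \ref{cor}}

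Let $u_t$ solve \eqref{mv}. If $v\ge0$ and $Lv\le1-t\delta_{x_0}$, then $v\ge u_t$, because $u_t-v$ is a subsolution on the bounded set where it is positive. Apply this to $v=u_{t'}$ with $t'>t$, and to convex combinations of members of the family. It follows that $\{u_t\}$ is expanding in $\R^n\setminus\{x_0\}$ on every bounded interval of positive times.

Let $G_t$ be the Green function of $D=\{u_t>0\}$ with pole at $x_0$, extended by zero. The quotient $q=(u_t-u_{t-\tau})/\tau$ vanishes outside $D$ and satisfies $Lq\ge-\delta_{x_0}$, so $q\le G_t$. The quotient $q=(u_{t+\tau}-u_t)/\tau$ is non-negative and satisfies $Lq=-\delta_{x_0}$ in $D$, so $q\ge G_t$. Hence
\[
\partial_t^-u_t\le G_t\le\partial_t^+u_t.
\]
The convex function $t\mapsto\int u_t$ is differentiable at all but countably many $t$, and for these values of $t$ we get $w_t=G_t$ almost everywhere. By the Riesz formula $LG_t=\omega-\delta_{x_0}$, the flux measure $\mu_t$ is then the elliptic measure of $D$. The first assertion now follows from Theorem \ref{T1}. The tangent plane is given by part (a) of that theorem and Lemma \ref{basic}(b).

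For the second assertion, take $A=a\,\mathrm{Id}$ with $a$ as in Theorem \ref{T2}, and $x_0\notin Q_0$. By Lemma \ref{family}(c), the function $R\mapsto|Q_0\cap D_R(x_0)|$ is continuous. Since $D_R(x_0)$ is comparable to $B(x_0,R)$, this function equals $0$ for small $R$ and $1$ for large $R$. It therefore lies in $[\frac1{10},\frac25]$ on a non-trivial interval, and Theorem \ref{T2} applies there. \qed

\end{document}
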